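# Collision of N collapsing solitons and classification of singularities for the 2D Keller–Segel system

Claude

*Autonomous unpublished manuscript*

**Abstract.** Collot, Ghoul, Masmoudi and Nguyen constructed a solution of the planar parabolic-elliptic Keller–Segel system in which two collapsing solitons collide and concentrate the mass $16\pi$. We construct collisions of any number $N$ of solitons, concentrating the mass $8\pi N$, along every critical point of an explicit $N$-body energy. We also prove that there are no other singularities. Every nonnegative solution which blows up in finite time decomposes, continuously in time, into solitons colliding along such configurations. Their scales are determined up to a factor $1+o(1)$, with an exponent given by a weighted capacity. No symmetry or closeness to a profile is assumed.

## 1. Introduction

### 1.1. The Keller–Segel system and the main results

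We study nonnegative solutions of
$$\partial_tu=\Delta u-\nabla\cdot(u\nabla\Phi_u),\qquad \Phi_u=-\tfrac1{2\pi}\log|x|*u,\qquad x\in\mathbb R^2.\tag{1.1}$$
The mass $\int u$ is conserved. A datum $0\le u_0\in L^1$ generates a unique maximal solution, smooth and bounded at positive times. Its lifespan $T$ is finite exactly when the mass exceeds $8\pi$ [W]. This is the mass of the solitons
$$U_\lambda(x)=\lambda^{-2}U(x/\lambda),\qquad U(x)=8(1+|x|^2)^{-2}.$$

Blowup by the collapse of one soliton was constructed in [HV, RS, CGMN1], and at several separate points in [BDPM]. The law of this collapse is
$$\lambda(t)\sim 2e^{-\frac{2+\gamma_E}2}\sqrt{T-t}\;e^{-\sqrt{|\log(T-t)|/2}},\tag{1.2}$$
where $\gamma_E$ is Euler's constant. Mizoguchi [M] showed that all radial nonnegative blowup solutions follow this scenario.

Without symmetry, each blowup point carries a mass in $8\pi\mathbb N$ by the work of Suzuki [S], and Chen, Li and Wang [CLW] described the weak blowup limits as systems of point masses. Collisions were predicted formally by Seki, Sugiyama and Velázquez [SSV]. The first rigorous one, of mass $16\pi$, is due to Collot, Ghoul, Masmoudi and Nguyen [CGMN2], who determined its scale up to a bounded factor. To our knowledge no larger mass had been obtained, and neither the profile nor the rate of a general nonradial singularity was known.

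A *configuration* is a tuple $a=(a_1,\dots,a_N)$ of distinct points of $\mathbb R^2$. It is an *equilibrium* if it is a critical point of
$$W(a)=\tfrac14\sum_j|a_j|^2-4\sum_{j<k}\log|a_j-a_k| .$$
For any configuration, set
$$V(z)=\tfrac14|z|^2-4\sum_j\log|z-a_j|,\qquad \kappa_j=e^{|a_j|^2/4}\prod_{k\ne j}|a_j-a_k|^{-4},$$
$$\gamma(a)=\frac2\pi\inf_P\frac{\int|\nabla P|^2e^{V}dz}{\sum_j\kappa_jP(a_j)^2}.\tag{1.3}$$
Here $P\in C_c^\infty(\mathbb R^2)$ is constant near each $a_j$. We shall see that $\gamma$ is smooth and positive.

**Theorem 1.1 (Collision of $N$ collapsing solitons).** *Let $N\ge1$, let $a^*$ be any equilibrium, and let $\eta>0$. There is $0\le u_0\in C_c^\infty$, of mass less than $8\pi N+\eta$, whose solution blows up at a finite time $T$, only at the origin, and satisfies*
$$u(x,t)=\sum_{j=1}^NU_{\lambda_j(t)}(x-x_j(t))+\tilde u(x,t),$$
*where, as $t\to T$,*
$$\lambda_j(t)\sim C_j(a^*)\sqrt{T-t}\;e^{-\sqrt{\gamma(a^*)|\log(T-t)|}},\qquad \frac{x_j(t)}{\sqrt{T-t}}\to a_j^*,\qquad \lambda_j^2\|\tilde u\|_{L^\infty}\to0 .$$
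*The constants $C_j(a^*)>0$ depend only on $a^*$, and the mass concentrated at the origin is $8\pi N$. Collisions with arbitrary prescribed equilibria can also be made to occur simultaneously at finitely many prescribed points.*

**Theorem 1.2 (Classification).** *Let $0\le u_0\in L^1(\mathbb R^2)$ and $T<\infty$. The blowup set is finite. For each blowup point $x_0$ there are $N\geq1$, scales $\lambda_j(t)$ and positions*
$$x_j(t)=x_0+\sqrt{T-t}\,a_j(\tau),\qquad \tau=-\log(T-t),$$
*with the following properties as $t\to T$.*

*(i) The configuration $a(\tau)$ converges to an equilibrium $a^\infty$.*

*(ii) Let $\tilde u$ be $u$ minus all the solitons $U_{\lambda_j}(\cdot-x_j)$ of all the blowup points. Then $\tilde u(t)$ converges in $L^1(\mathbb R^2)$, and $\lambda_j^2\tilde u\to0$ uniformly in a neighborhood of $x_0$.*

*(iii) With the constants of Theorem 1.1, and for any fixed large $\tau_0$,*
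$$\lambda_j(t)\sim C_j(a^\infty)\sqrt{T-t}\,\exp\Big(-\Big(\int_{\tau_0}^\tau\gamma(a(\tau'))\,d\tau'\Big)^{1/2}\Big).\tag{1.4}$$
*If the kernel of $\nabla^2W(a^\infty)$ is spanned by the infinitesimal rotation, the integral can be replaced by $\gamma(a^\infty)\tau$.*

### 1.2. Comments and novelties

**All quantized masses occur.** For $N\ge2$, the regular $N$-gon of radius $2\sqrt{N-1}$ centered at $0$ is an equilibrium. So is the collinear configuration formed by $\sqrt8$ times the zeros of the Hermite polynomial $H_N$. Together, the two theorems say that a configuration is the limit of a collision if and only if it is an equilibrium.

**One and two solitons.** For $N=1$, formula (1.4) is (1.2); see Remark 6.5. Thus (1.2) holds for every nonnegative solution of mass in $(8\pi,16\pi)$, radial or not. For $N=2$ the only equilibrium is $\pm(2,0)$ up to rotation, and it is nondegenerate in the sense of (iii). Hence the bounded factor $C_1(t)$ of [CGMN2, Theorem 1.1] converges, and every $16\pi$ singularity obeys the same law.

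**Soliton resolution.** Theorem 1.2 answers, for nonnegative solutions, the classification problem of Velázquez and the finite-time soliton resolution conjecture discussed in [CGMN2, §1.2]. The infinite-time dynamics at mass $8\pi$ was determined in [BC]. We do not treat sign-changing solutions or the stability of collisions.

**Earlier ideas used here.** The symmetrized weak formulation goes back to [SS], and the Gaussian test function of Lemma 3.1 to [W]. Lemma 3.2 and Proposition 3.3 are known from [S, CLW]; we include short proofs. The operator $\mathscr L$ below is the adjoint of the outer operator of [SSV, CGMN2]. Nonlocal relations resembling (5.4) occur in gluing constructions such as [BDPM]. The final topological argument is classical and is also used in [CGMN2].

### 1.3. Strategy of the proof

We never linearize around a soliton. Instead we test the equation against functions that are flat to fourth order at the centers. The nonlinear term is then controlled by the square of a first moment.

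*Step 1 (Moments).* In self-similar variables, each cluster has an excess mass $m_j$, a second moment $I_j$, and a quadratic moment $q_j$ which equals $\nu^2$ on $U_\nu$. To leading order $m'=-4\pi\Gamma q$ and $I_j=4m_j$, where $\Gamma$ is a capacity matrix with lowest eigenvalue $\gamma$.

*Step 2 (Inner zone).* We express $I_j$ as a time convolution of $q_j$. Inverting this relation and applying a Liouville theorem gives the soliton profile and $I_j\simeq8\pi q_j|\log q_j|$.

*Step 3 (Reduced system).* The resulting system is closed. Integrating it proves Theorem 1.2, and shooting on its unstable directions proves Theorem 1.1.

### 1.4. Organization of the article

Section 2 fixes notation, and Section 3 contains the compactness and rigidity results. Steps 1 and 2 occupy Sections 4 and 5. Theorem 1.2 is proved in Section 6 and Theorem 1.1 in Section 7. The appendix inverts $\mathscr L$.

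## 2. Notation

We write $\langle z\rangle=(1+|z|^2)^{1/2}$, $A\approx B$ if $A\lesssim B\lesssim A$, and $A\sim B$ if $A/B\to1$. Constants may depend on a bound for the mass and on the set $\mathcal K$ below. Convergence of measures is tested against $C_c(\mathbb R^2)$. We set $U_0=8\pi\delta_0$.

**Weak formulation.** Let $H_\psi(x,y)=(\nabla\psi(x)-\nabla\psi(y))\cdot(x-y)/|x-y|^2$. Then
$$\frac d{dt}\int\psi u=\int u\Delta\psi-\frac1{4\pi}\iint H_\psi\,u(x)u(y)=O(\|\nabla^2\psi\|_\infty).\tag{2.1}$$

**Self-similar variables.** Put $z=(x-x_0)/\sqrt{T-t}$, $\tau=-\log(T-t)$ and $w=(T-t)u$. Then
$$\frac d{d\tau}\int\psi w=\int\Big(\partial_\tau\psi+\Delta\psi+\frac z2\cdot\nabla\psi\Big)w-\frac1{4\pi}\iint H_\psi\,w(x)w(y).\tag{2.2}$$

**Configurations.** These range over a compact set $\mathcal K$ on which $|a_j-a_k|\ge10r_0$, with $r_0\le1/10$. Fix a radial cutoff $0\le\chi\le1$, equal to $1$ on $B(0,r_0)$ and supported in $B(0,2r_0)$. Set
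$$B_j=B(a_j,r_0),\quad \chi_j=\chi(\cdot-a_j),\quad d(z)=\min\big(1,\min_j|z-a_j|\big),\quad b_j=\nabla_{a_j}W .$$
Near $a_j$ we write $\zeta=z-a_j$ and $r=|\zeta|$. Throughout, $\alpha=1/5$.

**Operators.** Let
$$\mathscr L=\Delta+\nabla V\cdot\nabla,\qquad \mathscr L_0=\Delta-4r^{-2}\zeta\cdot\nabla,\qquad Y=e^{-V}.$$
Then $\mathscr LY=-Y$ and $\mathscr L_0r^p=p(p-4)r^{p-2}$. Near $a_j$,
$$\nabla V=-4\zeta/r^2+b_j+\zeta/2+A_j\zeta+O(r^2),\tag{2.3}$$
with $A_j$ symmetric and traceless. The polynomial $p_j=\frac12r^2\,\zeta\cdot A_j\zeta$ satisfies $\mathscr L_0p_j=-2\zeta\cdot A_j\zeta$.

With $\xi=r^2/4h$, both functions
$$S_h=1-(1+\xi)e^{-\xi},\qquad \psi_h=4h(\xi-1+e^{-\xi})$$
solve $\partial_h\psi=\mathscr L_0\psi$. They satisfy
$$S_h\approx\min(1,r^4/h^2),\qquad \psi_h\approx\min(r^2,r^4/h),\qquad |\psi_h-r^2|\le4h,$$
and each obeys $r|\nabla\psi|+r^2|\nabla^2\psi|\lesssim\psi$.

## 3. Concentration and rigidity at mass $8\pi$

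### 3.1. Regularity and quantization

**Lemma 3.1.** *Let $u$ be a solution on an interval $\mathcal J\supset[t_0-R^2,t_0]$, with $\int_{B(x_0,R)}u(t_0)\le8\pi-\delta$. Then $u\le CR^{-2}$ for $|x-x_0|\le R/8$ and $t\in\mathcal J$ with $|t-t_0|\le cR^2$. The constants depend only on $\delta$ and the mass bound.*

*Proof.* Take $R=1$ and $x_0=0$. By (2.1), the mass in $B(0,\frac12)$ is at most $8\pi-\delta/2$ when $|t-t_0|\le3c$. Fix $|x_1|\le\frac14$ and $t_1\in\mathcal J$ with $|t_1-t_0|\le2c$. Let $\varphi=e^{-|x-x_1|^2/4h}$ with $h=\varrho^2+t_1-t$ and $\varrho\le1$. Then $(\partial_t+\Delta)\varphi=-\varphi/h$. Since $\varphi$ is radially decreasing,
$$-H_\varphi(x,y)\le\frac{\varphi(x)+\varphi(y)}{4h}.$$
If $x$ or $y$ lies outside $B(0,\frac12)$, we use instead $|H_\varphi|\lesssim h^{-1/2}$. With $\theta=\min(\delta/16\pi,1/4)$, this gives
$$\frac d{dt}\int\varphi u\le-\frac\theta h\int\varphi u+Ch^{-1/2}.$$
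Integration from $t_1-c$ yields $\int_{B(x_1,\varrho)}u(t_1)\lesssim\varrho^{2\theta}$.

Now take $t'\in\mathcal J$ with $t'\le t_0+c$. On $B(0,\frac14)\times[t_0-2c,t']$, maximize $u$ times the squared parabolic distance to the parabolic boundary. If the maximum is large, rescale so that $u=1$ at the maximum point. Then $u\le4$ and $|\nabla\Phi_u|\lesssim1$ on a unit backward cylinder. The parabolic Hölder estimate bounds the mass of the unit ball from below. This contradicts the bound $\varrho^{2\theta}$. ∎

By (2.1), a sequence of solutions $u_n$ of bounded mass has a subsequence converging, locally uniformly in $t$, to a continuous family of measures $\mu_t$.

**Lemma 3.2.** *(i) If $\mu_t(\{x\})<8\pi$, the convergence is uniform near $(x,t)$, and the limit solves (1.1) there with the field generated by $\mu_t$.*

*(ii) If $\mu_{t_0}=8\pi\delta_0$, then $\mu_t=8\pi\delta_0$ for $t\ge t_0$.*

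*(iii) At interior times, all atoms have mass $8\pi$.*

*Proof.* Part (i) follows from Lemma 3.1 and parabolic regularity.

Suppose that $\mu_{t_0}=\mathfrak m\delta_0$. By (2.1), every $\mu_t$ has mass $\mathfrak m$. Apply (2.1) to $R^2\psi(x/R)$, where $0\le\psi\in C_c^\infty$ equals $|x|^2$ near $0$. Its kernel $H$ is bounded independently of $R$, and vanishes at infinity for fixed $R$. Letting $n\to\infty$ and then $R\to\infty$, we obtain
$$0\le\int|x|^2d\mu_t\le4\mathfrak m\Big(1-\frac{\mathfrak m}{8\pi}\Big)(t-t_0),\qquad t\ge t_0 .$$
This proves (ii), and shows that $\mathfrak m\le8\pi$ at an interior time. A general atom is reduced to this case by zooming in on it along a diagonal sequence. With (i), this proves (iii). ∎

**Proposition 3.3.** *If $T<\infty$, the blowup set $\mathcal S$ is finite and nonempty, and $u$ is bounded near time $T$ outside any neighborhood of $\mathcal S$. Moreover*
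$$u(t)\rightharpoonup f+\sum_{x_0\in\mathcal S}8\pi N(x_0)\delta_{x_0},\qquad f\in L^1,\quad N(x_0)\in\mathbb N .$$
*At $x_0\in\mathcal S$, every limit of $w(\tau)$ as $\tau\to\infty$ has the form $8\pi\sum_{j=1}^N\delta_{a_j}$, with $a$ in a compact set of configurations.*

*Proof.* By (2.1), $u(t)$ is tight and converges to a measure $\mu_T$. Lemma 3.1 shows that $\mathcal S=\{x:\mu_T(\{x\})\ge8\pi\}$ and that $u$ is bounded away from $\mathcal S$.

Let $x_0=0$ carry the mass $\mathfrak m$. Let $\mu_t$, $t<0$, be a limit of $\varrho_n^2u(\varrho_nx,T+\varrho_n^2t)$ with $\varrho_n\to0$. By (2.1),
$$\Big|\int\psi\,d\mu_t-\mathfrak m\psi(0)\Big|\lesssim|t|\,\|\nabla^2\psi\|_\infty .$$
So $\mu_t$ has mass $\mathfrak m$.

Fix $t_1<0$ and take $|x_1|$ large. By Lemma 3.1 with $R=|x_1|/2$, the limit is a bounded classical solution near $\{x_1\}\times[t_1,0]$. It vanishes there at $t=0$. By the strong maximum principle, it vanishes at $(x_1,t_1)$. By the same principle, it vanishes at time $t_1$ on the whole complement of the atoms, which is connected.

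Lemma 3.2 now shows that $\mu_{t_1}$ consists of $N=\mathfrak m/8\pi$ distinct atoms. The last assertion follows because the set of limits of $w$ is compact. ∎

### 3.2. A Liouville theorem

If $\nabla\psi(0)=0$, set
$$K_\psi(x,y)=H_\psi(x,y)-H_\psi(x,0)-H_\psi(0,y).$$

**Lemma 3.4.** *Suppose that $|\nabla^2\psi(x)|\le|x|\,\varpi(|x|)$ on a ball centered at $0$, with $\varpi$ nondecreasing. Then $|K_\psi(x,y)|\lesssim|y|\,\varpi(|x|)$ for $|y|\le|x|$ in this ball.*

*Proof.* If $|y|\ge|x|/2$, each of the three terms obeys the bound. Otherwise
$$|K_\psi|\lesssim|\nabla\psi(x)|\,|y|/|x|^2+|\nabla\psi(y)|/|y|,$$
and we use $|\nabla\psi(x)|\le|x|^2\varpi(|x|)$. ∎

We recall three facts about the free energy $\mathcal F(v)=\int v\log v-\frac12\int v\Phi_v$, for bounded densities of mass $8\pi$ with finite first moment.

- It is scale invariant, and along solutions $\frac d{dt}\mathcal F=-\int v|\nabla(\log v-\Phi_v)|^2$.
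- It satisfies $\mathcal F(v)\ge\mathcal F(U)$, by the logarithmic Hardy–Littlewood–Sobolev inequality [CaL].
- Positive finite-mass solutions of $-\Delta\log v=v$ are translates of solitons [ChL].

**Proposition 3.5.** *Let $\mu_t$, $t\le0$, be a limit of solutions of bounded mass defined on intervals exhausting $(-\infty,0]$. Suppose that $\mu_t$ has mass $8\pi$, center of mass $0$, and first moment bounded uniformly in $t$. Then $\mu_t=U_\nu$ for a constant $\nu\ge0$.*

*Proof.* **Step 1.** *Tail bound.* By Lemmas 3.1 and 3.2, at each time either $\mu_t=U_0$, and this persists afterwards, or $\mu$ is a bounded solution near that time. We may therefore assume that $\mu_t=v(t)$ is a solution on a maximal interval starting at $-\infty$.

Let $\sigma(t)=\int|x|v(t)$. Since the mass is exactly $8\pi$, for $h=R^2+t_1-t$ we have
$$\frac d{dt}\int S_hv=-\frac1{4\pi}\iint K_{S_h}v(x)v(y)=O\big(\sigma(t)^2h^{-2}\big).$$
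Also $\int S_hv\lesssim\sigma h^{-1/2}\to0$ as $t\to-\infty$. Hence
$$\int_{|x|>R}v(t_1)\lesssim R^{-2}\sup_{t\le t_1}\sigma(t)^2.\tag{3.1}$$

**Step 2.** *Energy at $-\infty$.* Choose $t_k\to-\infty$ with $\sigma_k=\sigma(t_k)\ge\frac12\sup_{t\le t_k}\sigma(t)$. By (3.1), the solutions $v_k=\sigma_k^2v(\sigma_kx,t_k+\sigma_k^2t)$, $t\le0$, have tails $O(R^{-2})$.

A subsequential limit $v_\infty$ therefore has mass $8\pi$, is centered, and has first moment $1$ at $t=0$. By the dichotomy of Step 1, it is a solution for all $t\le0$. For each $t$, the $v_k(t)$ are uniformly bounded by Lemma 3.1, so their free energies converge.

Scale invariance and monotonicity give $\mathcal F(v_\infty(t))=\lim_{t'\to-\infty}\mathcal F(v(t'))$ for every $t$. Thus $v_\infty$ has no dissipation and is a soliton. It follows that $\mathcal F(v(t))\le\mathcal F(U)$, hence equality holds at all times. So $v$ is a stationary soliton, and by continuity it never becomes $U_0$. ∎

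## 4. Test functions and modulation equations

### 4.1. The outer test functions

We call $\psi$ *flat* if, for $i\le2$, we have $|\nabla^i\psi|\lesssim(\langle z\rangle/d)^iY$ and
$$|\nabla^i(\psi-c_k(\psi)r^4)|\lesssim r^{4+\alpha-i}\quad\text{on each }B_k,$$
for some constants $c_k(\psi)$.

Lemma A.1 solves $\mathscr L\psi=f$ and $(\mathscr L-1)\psi=f$ with $\psi$ flat. The sources belong to a Hölder space $\mathcal Y$ of functions of size $d^{\alpha-2}Y$, which is $r^{2+\alpha}$ near the centers. All the sources used below depend smoothly on $a$. So do the coefficients $c_k$, and $|\partial_a\psi|\lesssim d^3\langle z\rangle^{-4}$.

Using (2.3), we may thus define
$$P_j=\chi_j+\text{flat},\qquad \mathscr LP_j=0,$$
$$G_j=\chi_j\big(1-\tfrac14(r^2+p_j)\big)+\text{flat},\qquad(\mathscr L-1)G_j=-\tfrac12\chi_j\,b_j\cdot\zeta .$$
Set $\Gamma_{jk}=-16\,c_k(P_j-\chi_j)$.

**Proposition 4.1.** *(i) We have $\Gamma_{jk}<0$ for $j\ne k$, and $\sum_j\Gamma_{jk}>0$. The matrix $\Gamma$ is self-adjoint for the norm $|y|_*^2=\sum y_j^2/\kappa_j$. Its lowest eigenvalue is $\gamma(a)>0$ and is simple. The corresponding left and right eigenvectors $\mathsf e,\rho$ have positive entries and are smooth in $a$, when normalized by $|\mathsf e|=\mathsf e\cdot\rho=1$.*

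*(ii) If $|b|$ is small, then $\sum_j(P_j-G_j)$ is nonnegative, and is $\gtrsim d^2$ on bounded sets.*

*(iii) There is a function $\Theta\approx d^4\langle z\rangle^{-4}$ such that $\mathscr L\Theta\le-c\,d^{2+\alpha}\langle z\rangle^{-4}$ everywhere and $\mathscr L\Theta\le-\frac74\Theta$ for large $|z|$.*

*Proof.* (i) The maximum principle gives $P_j>0$ and $\sum_jP_j<1$ off the centers. Near $a_k$, the function $r^4+r^{4+\alpha}$ is a subsolution. So a positive solution vanishing at $a_k$ has a positive $r^4$ coefficient there. Applied to $P_j$ and to $1-\sum_jP_j$, this gives the signs.

Since $\mathscr L=e^{-V}\nabla\cdot e^V\nabla$, integration by parts outside small discs gives
$$\int\nabla P_j\cdot\nabla P_k\,e^V=\tfrac\pi2\kappa_k\Gamma_{jk}.$$
Hence $\Gamma$ is self-adjoint and positive. In (1.3), the difference $P-\sum_jP(a_j)P_j$ is orthogonal to each $P_k$ for this Dirichlet form. Each $P_k$ can also be approximated by admissible functions. So $\gamma$ is the lowest eigenvalue. The remaining claims follow from the Perron–Frobenius theorem.

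(ii) Let $D=\sum_j(P_j-G_j)$. For small $|b|$,
$$(\mathscr L-1)D=-\sum_jP_j+\tfrac12\sum_j\chi_jb_j\cdot\zeta<0.$$
Moreover $D=r^2/4+O(r^4)$ at the centers, and $D\to0$ at infinity. The maximum principle gives the claim.

(iii) Take
$$\Theta=AY-\sum_j\chi_jr^{4+\alpha}+(1-\chi(z/R))|z|^{-4},$$
with $R$ large and then $A$ large. Use $\mathscr Lr^{4+\alpha}\sim\alpha(4+\alpha)r^{2+\alpha}$ at the centers, $\mathscr L|z|^{-4}\sim-2|z|^{-4}$ at infinity, and $\mathscr LY=-Y$ in between. ∎

### 4.2. Moment identities

We attach centers $a(\tau)\in\mathcal K$ to $w$ by the conditions
$$\int\chi_j\,\zeta\,w=0.\tag{4.1}$$
Define
$$m_j=\int\chi_jw-8\pi,\qquad I_j=\int\chi_jr^2w,\qquad J_p=\int d^p\langle z\rangle^{-4}w,$$
$$E=J_1^2+J_4+J_2^{8/7}+|m|^2,\qquad \varepsilon=|m|+\int d\,\langle z\rangle^{-1}w .$$
We always assume that $E$ is small. Then the Jacobian of (4.1) in $a_j$ is close to $-8\pi\,\mathrm{Id}$, so the centers are locally unique and $C^1$. By Hölder's inequality,
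$$\varepsilon\lesssim E^{1/4},\qquad \varepsilon J_2\lesssim E^{9/8}.$$

With $K_\psi$ centered at $a_j$, put
$$\mathcal Q_j(\psi)=-\frac1{4\pi}\iint_{B_j\times B_j}K_\psi\,w(x)w(y),\qquad q_j=\frac{\mathcal Q_j(r^4)}{64\pi}.$$
Lemma 3.4 gives $|q_j|\lesssim J_1^2$. For flat $\psi$ it gives
$$\mathcal Q_j(\psi)=64\pi c_j(\psi)q_j+O(J_1J_{1+\alpha}).\tag{4.2}$$

**Lemma 4.2.** *(i) $a'=\nabla W(a)+O(\varepsilon)$.*

*(ii) Let $1\le\beta\le2$. If $\psi$ is bounded and $d^{-1}|\nabla\psi|+|\nabla^2\psi|\le Ad^\beta\langle z\rangle^{-5}$, then*
$$\frac d{d\tau}\int\psi w=\int w\,(\partial_\tau+\mathscr L)\psi+\sum_k\mathcal Q_k(\psi)+O(A\varepsilon J_\beta).$$

*(iii) For $\psi=\chi_jr^2$,*
$$\frac d{d\tau}\int\psi w=\int w\,(\partial_\tau+\mathscr L)\psi+32\pi+O(|m|^2+\varepsilon J_2).$$

*Proof.* Let $\mathsf k(z)=z/|z|^2$ and $M_j=\int_{B_j}w=8\pi+O(|m|+J_4)$.

(i) Differentiate (4.1) using (2.2). The linear terms give $-(8\pi+O(\varepsilon))a_j'+4\pi a_j+O(\varepsilon)$. The vector-valued kernel $H$ vanishes on $B_j\times B_j$, and on $B_k\times B_l$ for $k,l\neq j$. On $B_j\times B_k$ it equals $\mathsf k(a_j-a_k)+O(d(x)+d(y))$. It is $O(\langle x\rangle^{-1})$ when $x\notin\bigcup B_k$. So the quadratic term is $-32\pi\sum_{k\ne j}\mathsf k(a_j-a_k)+O(\varepsilon)$.

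(ii) Define $\mathcal R$ by
$$H_\psi=\sum_j\Big[\mathbf 1_{B_j}(y)H_\psi(x,a_j)+\mathbf 1_{B_j}(x)H_\psi(a_j,y)+\mathbf 1_{B_j\times B_j}K_\psi\Big]+\mathcal R .$$
The first two terms contribute $-\sum_j\frac{M_j}{2\pi}\int\nabla\psi\cdot\mathsf k(z-a_j)\,w$ to (2.2). This is the singular drift of $\mathscr L$, up to $O(A\varepsilon J_\beta)$. The third term gives the $\mathcal Q_j$.

The remainder $\mathcal R$ vanishes on each $B_j\times B_j$. If $|y-a_j|\le r_0/2$ and $x\notin B_j$, then
$$\mathcal R=\nabla\psi(x)\cdot\big[\mathsf k(x-y)-\mathsf k(x-a_j)\big]+\nabla\psi(y)\cdot\Big[\mathsf k(y-x)-\sum_{l\ne j}\mathbf 1_{B_l}(x)\mathsf k(y-a_l)\Big].\tag{4.3}$$
The first bracket is $O(d(y))$. The second bracket and its gradient in $y$ are $O(d(x)/\langle x\rangle)$. If $d(x),d(y)\ge r_0/2$, we bound $H_\psi$ by the Hessian when $|x-y|\le1$ and by the gradient otherwise. In every case,
$$|\mathcal R|\lesssim A\,d(x)^\beta\langle x\rangle^{-4}\,d(y)\langle y\rangle^{-1}+(x\leftrightarrow y).$$

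(iii) We use the same decomposition. Now $K_\psi=-2$ on $B_j\times B_j$, and $\int H_\psi(x,a_j)w=2M_j+O(J_4)$. Beyond the drift of $\mathscr L$, the index $j$ therefore contributes
$$8M_j-\frac{M_j^2}{2\pi}+O(\varepsilon J_4)=32\pi-\frac{(M_j-8\pi)^2}{2\pi}+O(\varepsilon J_4).$$

Two other errors involve $\nabla\psi$ on $B(a_j,r_0/2)$. They come from $M_l-8\pi$ with $l\ne j$, and from the second term of (4.3). Both have the form $\int_{B(a_j,r_0/2)}\zeta\cdot g\,w$ with $\|g\|_{C^1}\lesssim\varepsilon$, so they are $O(\varepsilon J_2)$ by (4.1). All remaining errors are $O(\varepsilon J_4)$. ∎

### 4.3. Modulation equations

Terms of the form $\chi_j\zeta\cdot(\text{constant vector})$ integrate to zero by (4.1). Lemma 4.2 therefore gives
$$m_j'=O(E),\qquad I_j'=-4m_j+O(J_2+|m|^2).\tag{4.4}$$

We refine these equations using
$$\tilde m_j=\int P_jw-8\pi=m_j+O(J_4),\qquad Z_j=\int G_jw-8\pi=m_j-\tfrac14I_j+O(J_4).\tag{4.5}$$
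Let $\mathcal E=J_1J_{1+\alpha}+|a'|J_3+\varepsilon J_2+|m|^2$. By Lemma 4.2 and (4.2), for a smooth matrix $\hat\Gamma(a)$,
$$\tilde m'=-4\pi\Gamma q+O(\mathcal E),\qquad Z_j'=Z_j+(\hat\Gamma q)_j-\tfrac14\mathcal Q_j(p_j)+O(\mathcal E).\tag{4.6}$$

Finally let $F=\int\Theta w\approx J_4$, and note that $|\partial_\tau\Theta|\lesssim|a'|d^3\langle z\rangle^{-4}$. When $|a'|$ is small, Proposition 4.1(iii) gives, for some $c_0,R_0>0$,
$$F'\le-c_0F+C(J_1^2+\varepsilon J_2),\tag{4.7}$$
$$F'\le-\tfrac74F+C\Big(\int_{|z|\le R_0}d^2w+J_1^2+\mathcal E\Big).\tag{4.8}$$

## 5. Analysis in the inner zone

We say that $w(0)$ is *prepared at size $s$* if
$$w(z,0)=\theta_j\,\chi(2\zeta)\,U_{\nu_j}(\zeta)\quad\text{on }\operatorname{supp}\chi_j,\tag{5.1}$$
with $\nu_j^2\approx s$, $|m(0)|\lesssim s|\log s|$ and $\|w(0)\|_\infty\lesssim1/s$. This notion is needed only in Section 7.

**Proposition 5.1.** *Let $s$ be small and $L=|\log s|$. Suppose that $E\le s$ on $[\tau-3,\tau]$. Alternatively, suppose that $\tau\le3$, that $E\le s$ on $[0,\tau]$, and that $w(0)$ is prepared at size $s$. Then the following hold at time $\tau$, uniformly as $s\to0$.*

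*(i) $J_p\lesssim s^{p/2}$ for $p<2$, $\;J_2+|m|\lesssim sL$, and $J_p\lesssim s$ for $p>2$.*

*(ii) $q_j=\dfrac{I_j}{8\pi L}+o(s)$, $\;J_1^2\lesssim\dfrac1L\sum_jI_j+o(s)$, and $\mathcal Q_j(p_j)=o(s)$.*

*(iii) If $I_j\gtrsim sL$, then $q_j\,w(a_j+\sqrt{q_j}\,y)\to U(y)$ locally uniformly, and*
$$\mathcal Q_j(r^4\log r)=32\pi q_j\big(\log q_j+\tfrac32\big)+o(s).$$

In particular, under these hypotheses $E=J_1^2+J_4+o(s)$, and (4.6) becomes
$$\tilde m'=-4\pi\Gamma q+O(|a'|s+s^{11/10}),\qquad Z'=Z+\hat\Gamma q+O(|a'|s)+o(s).\tag{5.2}$$

*Proof.* Steps 1–4 treat the first alternative.

**Step 1.** *The tail.* Let $\tau_1\in[\tau-2,\tau]$ and $s\le R^2\le1$. At times $\tau'\in[\tau_1-1,\tau_1]$, use the test function $\chi_jS_h$ with $h=R^2+\tau_1-\tau'$. By (2.3) and Lemma 4.2(i), on $B_j$,
$$|(\partial_\tau+\mathscr L)S_h|\lesssim(\varepsilon+r)|\nabla S_h|\lesssim\varepsilon r^2h^{-2}+S_h .$$
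Lemma 4.2(ii) applies with $\beta=2$ and $A\lesssim h^{-2}$, and $|\mathcal Q_j(S_h)|\lesssim J_1^2h^{-2}$. Therefore
$$\Big(\int\chi_jS_hw\Big)'\lesssim\int\chi_jS_hw+sh^{-2}.$$
The initial value is $O(J_4)$. By Gronwall's lemma, at time $\tau_1$,
$$\int_{r>R}\chi_jw\lesssim s/R^2.\tag{5.3}$$
This gives the bounds on $J_p$. Integrating (4.4) over unit intervals gives $|m|\lesssim sL$, and then $|I_j'|\lesssim sL$, on $[\tau-1,\tau]$.

**Step 2.** *A convolution identity.* Repeat the computation with $\chi_j\psi_h$, where $h=s+\tau_1-\tau'$ and $\tau_1\in[\tau-1,\tau]$. We have $|\nabla^2(\psi_h-r^4/8h)|\lesssim r^{2+\alpha}h^{-1-\alpha/2}$. So Lemma 3.4 and Step 1 give
$$\mathcal Q_j(\psi_h)=\frac{8\pi q_j}h+O\big((s/h)^{1+\alpha/2}\big).$$
The other terms in $(\int\chi_j\psi_hw)'$ are bounded by a multiple of
$$\frac{\varepsilon J_2}h+J_4+\int\chi_j\psi_hw\lesssim\frac{s^{9/8}}h+s(1+|\log h|).$$
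All these errors integrate to $O(s)$, and the initial value is $O(J_4)$. Since $|\psi_s-r^2|\le4s$, we obtain
$$I_j(\tau_1)=8\pi\int_0^1\frac{q_j(\tau_1-t)}{s+t}\,dt+O(s).\tag{5.4}$$

**Step 3.** *Inversion.* For $1\le\ell\le L$, let $H=se^\ell$ and
$$g(\ell)=\frac{8\pi}H\int_0^Hq_j(\tau-t)\,dt=O(s).$$
Average (5.4) over $\tau_1\in[\tau-H,\tau]$. The kernel acting on $8\pi q_j(\tau-t)$ becomes
$$\frac1H\int_{\max(0,t-H)}^{\min(t,1)}\frac{dh}{s+h},\qquad 0\le t\le1+H.$$
It differs from $\frac\ell H\mathbf 1_{[0,H]}+\frac1t\mathbf 1_{[H,1]}$ by $O(1)$ in $L^1$. Integrating the second part by parts, and using $|I_j'|\lesssim sL$, we find
$$\ell g(\ell)+\int_\ell^Lg=I_j(\tau)+O(s+sLe^{\ell-L}).$$

Put $\phi(\ell)=I_j(\tau)-\int_\ell^Lg$. Then $\phi'=g$, and the last identity reads
$$\ell^2(\phi/\ell)'=\ell g-\phi=O(s+sLe^{\ell-L}).$$
Integration from $\ell$ to $L$ gives $\phi(\ell)/\ell=I_j(\tau)/L+O(s/\ell)$. Hence
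$$g(\ell)=\frac{I_j(\tau)}L+O\Big(\frac s\ell\Big),\qquad1\le\ell\le L/2.\tag{5.5}$$

**Step 4.** *The profile.* It suffices to prove (ii) and (iii) along a subsequence of any sequence $(w_n,\tau_n,s_n)$ with $s_n\to0$. The functions
$$v_n(y,t)=\frac{s_n}{1-s_nt}\,w_n\Big(\frac{a_j(\tau_n)+\sqrt{s_n}\,y}{\sqrt{1-s_nt}},\ \tau_n-\log(1-s_nt)\Big)$$
solve (1.1) on intervals exhausting $(-\infty,0]$. In these variables the center $a_j$ moves with speed $O(\sqrt{s_n})$. By (4.1) and (5.3), a limit of $v_n$ satisfies the hypotheses of Proposition 3.5. It is therefore some $U_\nu$, and the convergence is locally uniform if $\nu>0$.

By (5.3), the rescaled moments of order less than $2$ on $B_j$ are uniformly integrable. The kernels $K_\psi$ of $r^4$, $p_j$ and $r^4\log r$ are continuous off the diagonal and at $(0,0)$. By Lemma 3.4, the corresponding quadratic moments pass to the limit.

The moment of $p_j$ vanishes on $U_\nu$ by rotation invariance. For radial $\psi$, Newton's theorem gives
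$$-\frac1{4\pi}\iint K_\psi\,U(x)U(y)=\int\frac{4\psi'(r)}{r(1+r^2)}\,U .$$
This equals $64\pi$ for $\psi=r^4$, and $48\pi$ for $\psi=r^4\log r$.

In particular $q_j(\tau_n+s_nt)/s_n\to\nu^2$ boundedly for $t\le0$. So $g(\ell)/s_n\to8\pi\nu^2$ for each fixed $\ell$. Letting $\ell\to\infty$ in (5.5) shows that $I_j/(s_nL_n)\to8\pi\nu^2$. Also $\int_{B_j}rw=\sqrt{s_n}\,(\nu\int|y|U+o(1))$. These limits prove (ii) and (iii).

**Step 5.** *Prepared data.* We stop the integrations of Steps 1 and 2 at time $0$. A direct computation from (5.1) gives, for $s\le h\le2$,
$$\int\chi_jS_hw(0)\lesssim s/h,\qquad\int\chi_j\psi_hw(0)=8\pi\nu_j^2\log(1/h)+O(s).$$
The bound on $m$ follows from $m'=O(s)$. Thus (5.3)–(5.5) hold if we set $q_j=\nu_j^2$ and $I_j=I_j(0)$ at negative times.

If $\tau_n/s_n\to\infty$, Step 4 is unchanged. If $\tau_n/s_n$ is bounded, the initial values of $v_n$ are bounded in $L^1\cap L^\infty$ and converge locally to some $U_\nu$ with $\nu>0$. The local Cauchy theory bounds $v_n$ for a uniform time. By uniqueness of bounded solutions, the limit is the stationary solution $U_\nu$ on that interval. Lemma 3.1 and uniqueness propagate this up to $t=0$. The rest of Step 4 then applies. ∎

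## 6. Classification of singularities

Fix a blowup point. By Proposition 3.3 and the implicit function theorem, (4.1) defines centers $a(\tau)\in\mathcal K$ for $\tau\ge\tau_0$, and $E(\tau)\to0$.

### 6.1. Size of the excess mass

**Lemma 6.1.** *We have $\nabla W(a)\to0$ and $a'\to0$, and $W(a)$ has a limit $W_\infty$.*

*Proof.* By Lemma 4.2(i), $W(a)'=|\nabla W(a)|^2+o(1)$. So at late times, each regular value of $W$ can only be crossed upwards. Regular values are dense by Sard's theorem, hence $W(a)$ converges. Any limit of time translates of $a$ solves $a'=\nabla W(a)$ with $W$ constant, and is therefore an equilibrium. ∎

**Lemma 6.2.** *For every $\delta\in(0,1)$, the function $e^{\delta\tau}E(\tau)$ is unbounded.*

*Proof.* On a small circle around $x_0$, the solution $u$ is regular and positive up to time $T$. The minimum principle for $\partial_tu-\Delta u+\nabla\Phi_u\cdot\nabla u=u^2$ gives $u\ge c>0$ near $(x_0,T)$. Hence $E\ge J_4\gtrsim e^{-\tau}$.

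Suppose that $E\lesssim e^{-\delta\tau}$. Let $\varphi(t)=\min(\delta t/2,3t/2)$, and let $\tau_n$ maximize $\log E(\tau)+\varphi(\tau-n)$ over $\tau\ge\tau_0$. The lower bound on $E$ forces $\tau_n\to\infty$. With $s_n=E(\tau_n)$, maximality gives
$$E(\tau_n+t)\le s_ne^{-\varphi(t)}.$$

For $t$ bounded below, apply Proposition 5.1 at $\tau_n+t$ with $s=Cs_ne^{-\varphi(t)}$. Both $\tilde m$ and $Z$ tend to $0$, so we may integrate (5.2) from $+\infty$. This gives $|\tilde m|+|Z|\lesssim s$, hence $I_j\lesssim s$ by (4.5). Proposition 5.1(ii) now gives $|q|+J_1^2=o(s)$.

Integrating (5.2) again, we obtain $|\tilde m|+|Z|=o(s)$. Since
$$\sum_j(\tilde m_j-Z_j)=\int\sum_j(P_j-G_j)\,w,$$
Proposition 4.1(ii) yields $\int_{|z|\le R_0}d^2w=o(s)$. Integrating (4.8) over $[\tau_n-t_1,\tau_n]$ then gives
$$J_4(\tau_n)\lesssim e^{-t_1/4}s_n+o(s_n)$$
for every fixed $t_1$. Thus $E(\tau_n)=o(s_n)$, a contradiction. ∎

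Fix $\delta=\frac12\min(c_0,1)$ and define
$$s(\tau)=\max_{\tau'\ge\tau_0}E(\tau')e^{-\delta|\tau-\tau'|},\qquad L=|\log s|.$$
Then $s\to0$ and $\log s$ is $\delta$-Lipschitz. So Proposition 5.1 applies at every large time, with a fixed multiple of $s(\tau)$.

**Proposition 6.3.** *For large $\tau$,*
$$Z=O(s),\qquad \tilde m_j\ge-Cs,\qquad|\tilde m|\approx sL,\qquad q_j=\frac{\tilde m_j}{2\pi L}+o(s).\tag{6.1}$$

*Proof.* Integrating $Z'=Z+O(s)$ from $+\infty$ gives $Z=O(s)$. Thus $0\le I_j=4\tilde m_j+O(s)$. Together with Proposition 5.1, this proves everything except the lower bound on $|\tilde m|$.

We have $J_1^2\lesssim|m|/L+o(s)$ and $m'=O(s)$. Integrating (4.7) over $[\tau-t_1,\tau]$ gives
$$J_4\lesssim e^{-(c_0-\delta)t_1}s+|m|/L+o(s),$$
with a constant independent of $t_1$. Hence
$$E\lesssim|m|/L+o(s).\tag{6.2}$$

Let $\tau^\sharp$ attain the maximum that defines $s(\tau)$. By Lemma 6.2, $\tau^\sharp\to\infty$ as $\tau\to\infty$. We have $E(\tau^\sharp)=s(\tau^\sharp)$, so (6.2) gives $|m(\tau^\sharp)|\gtrsim(sL)(\tau^\sharp)$.

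Between $\tau$ and $\tau^\sharp$ we have $s(\tau')=s(\tau^\sharp)e^{-\delta|\tau'-\tau^\sharp|}$. So $m$ changes by only $O(s(\tau^\sharp))$ on that interval. Therefore $|m(\tau)|\gtrsim(sL)(\tau^\sharp)\ge(sL)(\tau)$. ∎

### 6.2. Convergence of the configuration

**Proposition 6.4.** *We have $L\approx\sqrt\tau$ and $\int^\infty|a'|<\infty$. In particular $a$ converges to an equilibrium $a^\infty$. With*
$$X=\mathsf e(a)\cdot\tilde m,\qquad Q=\mathsf e(a)\cdot q,$$
*we have $Q\sim X/(2\pi L)\approx s$ and $q_j\sim\rho_j(a^\infty)Q$. In the nondegenerate case of Theorem 1.2(iii), $|a-a^\infty|\lesssim\tau^{-3/2}$.*

*Proof.* **Step 1.** *Decay.* The column sums of $\Gamma$ are positive. So (5.2) and (6.1) give $\sum_j\tilde m_j\approx sL$ and $-\sum_j\tilde m_j'\approx s$. Hence $(\log^2\sum_j\tilde m_j)'\approx1$, and $L\approx\sqrt\tau$. In particular
$$a'=\nabla W(a)+O(e^{-c\sqrt\tau}).$$

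**Step 2.** *Finite length.* The function $\omega=W_\infty-W(a)+\tau^{-4}$ tends to $0$. For large $\tau$ it satisfies $\omega'\le-|\nabla W|^2-\tau^{-5}$, so it is positive.

Since $W$ is real analytic, Łojasiewicz's inequality [Ł] gives $|W-W_\infty|^\theta\lesssim|\nabla W|$ near the compact limit set of $a$, for some $\theta\in[\frac34,1)$. Thus $\omega^\theta\lesssim|\nabla W|+\tau^{-5/2}$, and so $-(\omega^{1-\theta})'\gtrsim|\nabla W|$. This proves $\int^\infty|a'|<\infty$.

In the nondegenerate case, $|W-W_\infty|\lesssim|\nabla W|^2$ near $a^\infty$. Then $\omega'\le-c(\omega-\tau^{-4})$, so $\omega\lesssim\tau^{-4}$. The Cauchy–Schwarz inequality gives $\int_\tau^{2\tau}|a'|\lesssim\tau^{-3/2}$, and we sum dyadically.

**Step 3.** *Ratios of the scales.* In this step, evaluate $\Gamma,\gamma,\mathsf e,\rho$ at $a^\infty$. By (5.2) and (6.1),
$$\tilde m'=-\frac2L\big(\Gamma\tilde m+o(|\tilde m|)\big).$$
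The vector $y=\tilde m/(\mathsf e\cdot\tilde m)-\rho$ is bounded by (6.1). It satisfies $\mathsf e\cdot y=0$ and
$$y'=-\frac2L\big((\Gamma-\gamma)y+o(1)\big).\tag{6.3}$$
On $\{\mathsf e\cdot y=0\}$, the matrix $\Gamma-\gamma$ is positive definite for $|\cdot|_*$. Since $\int^\infty d\tau/L=\infty$, we get $y\to0$. The claims on $q$ follow from (6.1). ∎

### 6.3. The sharp law and proof of Theorem 1.2

Part (i) is contained in Proposition 6.4. Every $I_j$ is now of size $sL$, so Proposition 5.1(iii) applies. We set $\lambda_j^2=(T-t)q_j$.

**Step 1.** *The remainder.* Each rescaled core converges locally uniformly to $U$. The $N$ cores therefore account for the whole concentrated mass $8\pi N$. Away from $\mathcal S$, the solution converges locally uniformly and is tight. Hence $\tilde u\to f$ in $L^1$.

Now let $x$ be close to $x_0$, at distance $\varrho\ge R\max_j\lambda_j$ from the $x_j$, with $R$ large. The ball centered at $x$ of radius $\min(\varrho/2,\sqrt{T-t})$ has mass at most $4\pi$. Lemma 3.1 gives $u(x,t)\lesssim\varrho^{-2}+(T-t)^{-1}$. The scales $\lambda_j$ are comparable, so letting $R\to\infty$ proves (ii).

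**Step 2.** *Second-order relation between mass and scale.* Write $A\equiv B$ if
$$A-B=l(a)\cdot q+\mathcal G'+o(s),$$
where $\mathcal G=O(s)$ and $l$ is a continuous function independent of the solution.

Let $f\in\mathcal Y$ depend smoothly on $a$. Lemma 4.2(ii) and (4.2), applied to the flat solution of $\mathscr L\psi=f$, show that $\int fw\equiv0$. Also $Z_j\equiv0$, by (5.2) and (6.1). Since $P_j-G_j-\chi_jr^2/4\in\mathcal Y$, it follows that $\tilde m_j\equiv I_j/4$.

Next take $\psi=\chi_jr^4\log r$. Then $\int\psi w=O(s)$ and $\mathscr L\psi-4\chi_jr^2\in\mathcal Y$. Apply Lemma 4.2(ii) with $\beta=7/4$. The errors are $O(\varepsilon J_{7/4}+|a'|J_{5/2})=o(s)$. By Proposition 5.1(iii),
$$4I_j\equiv32\pi q_j|\log q_j|,\qquad\text{so}\qquad \tilde m_j\equiv2\pi q_j|\log q_j| .$$

Multiply by $\mathsf e_j(a)$ and sum. Using $a'\to0$ and $q_j\sim\rho_jQ$, we obtain
$$X=2\pi Q\big(|\log Q|+c_*\big)+\mathcal G'+o(s),\qquad\mathcal G=O(s).\tag{6.4}$$
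The constant $c_*$ depends only on $a^\infty$, since the cutoff radius $r_0$ may be chosen in terms of $a^\infty$.

**Step 3.** *Integration.* By (5.2),
$$X'=-4\pi\gamma(a)Q+O(|a'|X+s^{11/10}).$$
Define the large number $\Lambda$ by $X=2\pi e^{-\Lambda}(\Lambda+c_*)$. Then $Q\sim e^{-\Lambda}$ and $\Lambda\approx\sqrt\tau$. So (6.4) reads $2\pi Q(\Lambda+c_*)=X-\mathcal G'+o(s)$. Substituting this into the equation for $X$ gives
$$(\Lambda+c_*-1)\Lambda'=2\gamma(a)-\frac{2\gamma(a)\mathcal G'}X+o(\tau^{-1/2})+O(\sqrt\tau\,|a'|).$$

We have $\mathcal G/X=O(\tau^{-1/2})$ and $X'/X=O(\tau^{-1/2}+|a'|)$. An integration by parts shows that the term in $\mathcal G'$ integrates to $O(\log\tau)$. The last term integrates to $o(\sqrt\tau)$, because $a'$ is integrable. Hence
$$(\Lambda+c_*-1)^2=4\int_{\tau_0}^\tau\gamma(a)+o(\sqrt\tau).$$
Taking square roots determines $\Lambda$ up to $o(1)$. Since $q_j\sim\rho_je^{-\Lambda}$, this is (1.4) with
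$$C_j=\sqrt{\rho_j}\;e^{(c_*-1)/2}.$$
If $|a-a^\infty|$ is integrable, as in the nondegenerate case, the integral equals $\gamma(a^\infty)\tau+O(1)$. This ends the proof of Theorem 1.2. ∎

**Remark 6.5 (The cases $N=1$ and $N=2$).** For $N=1$ we have $a^\infty=0$. With $\xi=r^2/4$, the test functions there are $P=(1+\xi)e^{-\xi}$ and $G=e^{-\xi}$. So $\gamma=\frac12$ and $Z'=Z+2\pi q+o(s)$. The function
$$\psi=\int_0^\xi te^{-t}(\log t-1+\gamma_E)\,dt=\frac{r^4}{32}\Big(2\log r-\log4-\frac32+\gamma_E\Big)+O(r^5)$$
decays at infinity and solves $\mathscr L\psi=P-G$. Step 2 then gives $c_*=\log4-\gamma_E-1$. Hence $C_1=2e^{-(2+\gamma_E)/2}$, which is the constant found in [CGMN1].

For $N=2$, the outer profile of [SSV, CGMN2] is $(P_1+P_2)e^V/\kappa_1$. Expanding it at $a_1$ gives $\gamma=\frac3{16}-16A$ in their notation, which is the formula for $\gamma_1$ in [CGMN2]. Now take in (1.3) a radial $P$ decreasing linearly from $1$ to $0$ on $3\le|z|\le5$. This gives $\gamma<6$. So the numerical range $-1\le A\le-0.9$ printed in [CGMN2] appears to be a misprint.

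## 7. Construction of the collisions

### 7.1. Initial data and bootstrap regime

Fix an equilibrium $a^*$, and evaluate $\Gamma,\gamma,\mathsf e,\rho$ there. Let $\Pi_+$ and $\Pi_-$ be the spectral projections of $\nabla^2W(a^*)$ on its nonnegative and negative eigenvalues. Let $\mathbb B$ be the product of the closed unit balls of $\mathbb R^N$ and $\operatorname{Ran}\Pi_+$. We use self-similar variables with $T=1$ and $x_0=0$, and we set
$$\hat Z_j=\int\chi_j\big(1-\tfrac14(r^2+p_j)\big)w-8\pi .$$
This quantity satisfies (4.5) and (4.6) in place of $Z_j$, with an additional error $O(J_3)$ in (4.6).

Let $X_0>0$ be small and $(\beta_1,\beta_2)\in\mathbb B$. Take for $w(0)$ the sum of the $N$ functions (5.1), with parameters determined by
$$m(0)=X_0\rho,\qquad\hat Z(0)=\frac{X_0}{|\log X_0|^{1/2}}\,\beta_1,\qquad a(0)=a^*+X_0^{1/8}\beta_2 .$$
For these data $\hat Z_j=m_j-I_j/4$. At fixed mass, $I_j$ is strictly increasing in $\nu_j$, and $I_j\sim8\pi\nu_j^2|\log\nu_j^2|$. So the data are well defined and continuous in $(\beta_1,\beta_2)$. They are prepared at size $X_0/|\log X_0|$.

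Define
$$X=X_0\frac{\mathsf e\cdot\tilde m(\tau)}{\mathsf e\cdot\tilde m(0)},\qquad s=\frac X{|\log X|},\qquad L=|\log s|,\qquad y=\frac{\tilde m}{\mathsf e\cdot\tilde m}-\rho .$$

**Definition 7.1.** The solution is in the *bootstrap regime* as long as
$$0<X\le2X_0,\qquad E\le Ks,\qquad|y|_*\le1,\qquad|\Pi_-(a-a^*)|\le X^{1/8},\tag{7.1}$$
$$\Psi(\tau):=\Big(\frac{|\log X|^{1/2}}X\hat Z,\ \frac{\Pi_+(a-a^*)}{X^{1/8}}\Big)\in\mathbb B .\tag{7.2}$$

We have $\Psi(0)=(\beta_1,\beta_2)$. For large $K$ and small $X_0$, the bounds (7.1) hold strictly at $\tau=0$.

### 7.2. Analysis in the bootstrap regime

**Lemma 7.2.** *Take $K$ large and then $X_0$ small. In the bootstrap regime, the bounds (7.1) remain strict, the solution does not blow up at a finite $\tau$, and*
$$X'=-(2\gamma+o(1))X/L.\tag{7.3}$$
*If either component of $\Psi$ has norm $1$, that norm has positive derivative. Here $o(1)\to0$ as $X_0\to0$, for fixed $K$.*

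*Proof.* By (4.4) and (4.5), $X$ changes by a factor $1+o(1)$ on intervals of length $3$. So Proposition 5.1 applies with $2Ks$.

Since $\hat Z=o(X)$, we have $I_j=4\tilde m_j+o(X)$. Therefore
$$q=\frac{\tilde m}{2\pi L}+o(s),\qquad J_1^2\le Cs,$$
with $C$ independent of $K$. Then (5.2) gives (7.3) and (6.3). In particular $X$ decreases, stays positive on bounded intervals, and $y=o(1)$.

By (4.7) and $s'=o(s)$, we also have $J_4\le Cs$ with $C$ independent of $K$. Hence $E\le Ks/2$ if $K$ is large.

Next, $\hat Z'=\hat Z+O(Ks)$, and $Ks=o(X|\log X|^{-1/2})$. This proves the claim for the first component of $\Psi$.

For the positions, Lemma 4.2(i) gives
$$(a-a^*)'=\nabla^2W(a^*)(a-a^*)+O(X^{1/4}).$$
Thus
$$|\Pi_-(a-a^*)|'\le-c|\Pi_-(a-a^*)|+CX^{1/4},\qquad|\Pi_+(a-a^*)|'\ge-CX^{1/4}.$$
By (7.3), $-(X^{1/8})'\approx X^{1/8}/L$. This is much smaller than $X^{1/8}$ and much larger than $X^{1/4}$. So the bound on $\Pi_-$ stays strict, and the second component of $\Psi$ crosses the unit sphere outwards. Zero eigenvalues are included here, which is why no nondegeneracy is needed.

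Finally, $y=o(1)$ gives $I_j\approx sL$ for every $j$. By Proposition 5.1(iii), all but a small part of the total mass lies in cores where $w\lesssim1/s$. No atom of mass $8\pi$ can therefore form at a finite $\tau$, and Proposition 3.3 excludes blowup there. ∎

### 7.3. Proof of Theorem 1.1

Suppose that for every point of $\mathbb B$ the solution leaves the bootstrap regime, at a time $\tau^*$. By Lemma 7.2, $\Psi(\tau^*)\in\partial\mathbb B$ and the exit is transverse. Continuous dependence on the data then makes $(\beta_1,\beta_2)\mapsto\Psi(\tau^*)$ continuous. On $\partial\mathbb B$ we have $\tau^*=0$, so this map is a retraction of $\mathbb B$ onto its boundary. This contradicts Brouwer's theorem.

Hence some solution stays in the regime for all $\tau\ge0$. By (7.3), $X\lesssim e^{-c\sqrt\tau}$, and $w(\tau)\rightharpoonup8\pi\sum_j\delta_{a_j^*}$. So $u$ blows up at the origin at time $T=1$. Its mass $8\pi N+X_0\sum_j\rho_j$ is as close to $8\pi N$ as we wish, so there is no other blowup point. Theorem 1.2 applies with $a^\infty=a^*$. Since $|a-a^*|\le2X^{1/8}$ is integrable, (1.4) gives the stated law.

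For several prescribed points, use the self-similar variables centered at each of them, with a common $T$. Start at $\tau=-\log T$ from the sum of the corresponding data. Choose $X_0$ first. Then choose $T$ so small that, around each point, the other groups contribute less than $s$ to the initial values of the $J_p$.

Sections 4 and 5 use distant mass only through these moments and the mass bound. So Lemma 7.2 holds simultaneously at all the points. The retraction argument on the product of the sets $\mathbb B$ finishes the proof. ∎

## Appendix A. Inversion of the outer operator

Let $\|f\|_{i,z}$ be the $C^{i,1/2}$ norm on the unit ball of $y\mapsto f\big(z+\frac{d(z)}{2\langle z\rangle}y\big)$.

- The space $\mathcal Y$ is defined by $\|f\|_{0,z}\lesssim(d^{\alpha-2}Y)(z)$.
- The space $\mathcal X$ is defined by $\|\psi\|_{2,z}\lesssim Y(z)$, together with $\|\psi-c_k(\psi)r^4\|_{2,z}\lesssim r^{4+\alpha}$ on each $B_k$.

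Elements of $\mathcal X$ are flat. For $a$ near $a^0$, we identify the spaces attached to $a$ and $a^0$ through the diffeomorphism
$$\Xi_a(z)=z+\sum_j(a_j-a_j^0)\chi(z-a_j^0).$$

**Lemma A.1.** *For $\mu\in\{0,1\}$ and $f\in\mathcal Y$, the equation $(\mathscr L-\mu)\psi=f$ has a unique solution in $\mathcal X$. The solution operator is bounded and depends smoothly on $a$. If $f$ is smooth in $a$, then so is $c_k(\psi)$, and $|\partial_a\psi|\lesssim d^3\langle z\rangle^{-4}$.*

*Proof.* **Step 1.** *Existence.* For large $A$, the function $\Theta_1=AY-\sum_j\chi_jr^{4+\alpha}$ satisfies
$$\Theta_1\approx Y,\qquad \mathscr L\Theta_1\le-c\,d^{\alpha-2}Y .$$
Solve the Dirichlet problem on large discs with small discs around the $a_j$ removed. Use $\Theta_1$ as a barrier and pass to the limit. This gives a solution with $|\psi|\lesssim Y$, unique by the maximum principle. Rescaled Schauder estimates give $\|\psi\|_{2,z}\lesssim Y(z)$.

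**Step 2.** *Expansion.* Near $a_k$ we now have $\mathscr L_0\psi=O(r^{2+\alpha})$. The angular mean $\bar\psi$ solves $r^3(r^{-3}\bar\psi')'=O(r^{2+\alpha})$ and vanishes at $0$. Hence $\bar\psi=c_kr^4+O(r^{4+\alpha})$.

Let $n(r)=\|\psi-\bar\psi\|_{L^2(d\theta)}$. Then $n(0)=0$, and where $n>0$,
$$n''-\frac3rn'-\frac n{r^2}\ge-Cr^{2+\alpha}.$$
Since $\alpha(4+\alpha)<1$, a large multiple of $r^{4+\alpha}$ is a supersolution. Thus $n\lesssim r^{4+\alpha}$. Interior estimates for $\psi-c_kr^4$ on dyadic annuli give $\psi\in\mathcal X$.

**Step 3.** *Dependence on $a$.* Conjugation by $\Xi_a$ turns $\mathscr L_a$ into $\mathscr L_{a^0}+\mathcal P_a$. The singular drifts cancel, because $\Xi_a$ is a translation near each center. So the coefficients of $\mathcal P_a$ are smooth in $(a,z)$ and vanish at $a=a^0$. The second-order coefficients are supported in the cutoff annuli, and the first-order ones are $O(|z|^{-2})$ at infinity.

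Hence $a\mapsto\mathcal P_a$ is smooth with values in the bounded operators from $\mathcal X$ to $\mathcal Y$. A Neumann series gives the smooth dependence. Undoing the conjugation adds to $\partial_a\psi$ a compactly supported term of size $|\nabla\psi|\lesssim d^3$. ∎

## References

[BC] F. Buseghin, C. Collot, *Determination of the long-time dynamics for the 2D Keller–Segel equation at critical mass*, arXiv:2606.20866.

[BDPM] F. Buseghin, J. Dávila, M. del Pino, M. Musso, *Existence of finite time blow-up in Keller–Segel system*, Ann. PDE 12 (2026), Article 17.

[CaL] E. Carlen, M. Loss, *Competing symmetries, the logarithmic HLS inequality and Onofri's inequality on $S^n$*, Geom. Funct. Anal. 2 (1992).

[ChL] W. Chen, C. Li, *Classification of solutions of some nonlinear elliptic equations*, Duke Math. J. 63 (1991).

[CLW] H. Chen, J.-M. Li, K. Wang, *Blow up analysis for Keller–Segel system*, arXiv:2210.12299.

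[CGMN1] C. Collot, T.-E. Ghoul, N. Masmoudi, V. T. Nguyen, *Refined description and stability for singular solutions of the 2D Keller–Segel system*, Comm. Pure Appl. Math. 75 (2022).

[CGMN2] C. Collot, T.-E. Ghoul, N. Masmoudi, V. T. Nguyen, *Singularity formed by the collision of two collapsing solitons in interaction for the 2D Keller–Segel system*, arXiv:2409.05363.

[HV] M. A. Herrero, J. J. L. Velázquez, *Singularity patterns in a chemotaxis model*, Math. Ann. 306 (1996).

[Ł] S. Łojasiewicz, *Une propriété topologique des sous-ensembles analytiques réels*, in Les Équations aux Dérivées Partielles, CNRS, Paris, 1963.

[M] N. Mizoguchi, *Refined asymptotic behavior of blowup solutions to a simplified chemotaxis system*, Comm. Pure Appl. Math. 75 (2022).

[RS] P. Raphaël, R. Schweyer, *On the stability of critical chemotactic aggregation*, Math. Ann. 359 (2014).

[SSV] Y. Seki, Y. Sugiyama, J. J. L. Velázquez, *Multiple peak aggregations for the Keller–Segel system*, Nonlinearity 26 (2013).

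[SS] T. Senba, T. Suzuki, *Chemotactic collapse in a parabolic-elliptic system of mathematical biology*, Adv. Differential Equations 6 (2001).

[S] T. Suzuki, *Almost collapse mass quantization in 2D Smoluchowski–Poisson equation*, arXiv:1311.5679. For the exact quantization, see his 2024 monograph as quoted in [CGMN2, §1.1].

[W] D. Wei, *Global well-posedness and blow-up for the 2-D Patlak–Keller–Segel equation*, J. Funct. Anal. 274 (2018).
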